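# The strong tree property and the singular cardinal hypothesis

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove in ZFC that the strong tree property at $\kappa$ implies SCH at every singular $\mu>\kappa$ with $\mu<\aleph_\mu$. In particular, the strong tree property at $\aleph_2$ implies SCH at $\aleph_\omega$. If $\kappa$ is weakly inaccessible, or if weak squares hold at the singular cardinals above $\kappa$, we obtain SCH everywhere above $\kappa$. We also answer questions of Lambie-Hanson and Adkisson by showing that the super tree property does not imply the concrete narrow system property.

## 1. Introduction

Throughout, $\kappa\ge\aleph_2$ is regular and *small* means of size $<\kappa$.

A *$(\kappa,\lambda)$-tree* assigns to each small $x\subseteq\lambda$ a nonempty $T_x\subseteq\mathcal P(x)$, so that $t\cap y\in T_y$ whenever $t\in T_x$ and $y\subseteq x$. It is *thin* if every $T_x$ is small. A *branch* is a set $b$ with $b\cap x\in T_x$ for all $x$.

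$\mathrm{TP}(\kappa,\lambda)$ says that every thin $(\kappa,\lambda)$-tree has a branch. It gets stronger as $\lambda$ grows. The *strong tree property* $\mathrm{TP}_\kappa$ says that it holds for all $\lambda$. The *super tree property* $\mathrm{ITP}_\kappa$ says moreover that, for any choice of $d_x\in T_x$, some branch satisfies $b\cap x=d_x$ for stationarily many $x$.

We say that *SCH holds at* a singular $\mu$ if $\mu^{\operatorname{cf}\mu}=\mu^+$ whenever $\lambda^{\operatorname{cf}\mu}<\mu$ for all $\lambda<\mu$.

### Previous results

For strongly inaccessible $\kappa$, $\mathrm{TP}_\kappa$ is equivalent to strong compactness, so it implies SCH above $\kappa$ by Solovay [15]. The following questions are stated in [11].

1. Does $\mathrm{TP}_\kappa$, or $\mathrm{ITP}_\kappa$, always imply SCH above $\kappa$?
2. Can $\mathrm{TP}_\kappa$ hold at every regular $\kappa\ge\aleph_2$?
3. Does $\mathrm{TP}_\kappa$ imply the concrete narrow system property $\mathrm{cNSP}_\kappa$ (defined in §2)?

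SCH was known to follow from PFA (Viale [18]), from ISP (Viale [19] and Krueger [10]), from a weakening of ISP (Lambie-Hanson and Stejskalová [12]), and from $\mathrm{cNSP}_\kappa$ (Lambie-Hanson [11]). Adkisson [4] records Questions 1 and 3 as open in October 2026. To my knowledge, no instance of SCH had been derived from $\mathrm{TP}_\kappa$ or $\mathrm{ITP}_\kappa$ alone when $\kappa$ is not strongly inaccessible.

Towards Question 2, ITP can hold at all $\aleph_n$ with $n\ge2$ [6, 17], and at $\aleph_{\omega+1}$ [7]. The strong tree property can hold at all regular cardinals in $[\aleph_2,\aleph_{\omega+1}]$ [2], and at many successors of singulars [3]. The ordinary tree property can hold at all regular cardinals in $[\aleph_2,\aleph_{\omega^2+3}]$ with $\aleph_{\omega^2}$ strong limit [5].

### New results

**Theorem A.** Let $\mu=\aleph_\delta>\kappa$ be singular with $\delta<\mu$, and let $\tau=\max(\kappa,|\delta|)$. If $\mathrm{TP}(\kappa,\mu)$ holds, then
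$$\operatorname{pp}(\mu)=\operatorname{cf}([\mu]^\tau,\subseteq)=\mu^+.$$
Hence $\mu^{\operatorname{cf}\mu}=\mu^+\cdot\tau^{\operatorname{cf}\mu}$, and SCH holds at $\mu$.

For example, $\mathrm{TP}(\aleph_2,\aleph_\omega)$ implies $\aleph_\omega^{\aleph_0}=\aleph_{\omega+1}\cdot2^{\aleph_0}$.

**Theorem B.** Assume $\mathrm{TP}_\kappa$ and one of the following.

- (I) $\kappa$ is weakly inaccessible.
- (II) For every singular $\gamma>\kappa$ with $\operatorname{cf}\gamma<\kappa$, the set $\{\delta<\gamma^+:\operatorname{cf}\delta=\kappa\}$ is in the approachability ideal $I[\gamma^+]$. (This follows from $\square^*_\gamma$.)

Then every singular $\mu>\kappa$ satisfies $\operatorname{pp}(\mu)=\mu^+$ and $\mu^{\operatorname{cf}\mu}=\mu^+\cdot\kappa^{\operatorname{cf}\mu}$.

**Theorem C.** Relative to a supercompact cardinal, it is consistent that $\mathrm{ITP}_{\aleph_2}$ holds and $\mathrm{cNSP}_{\aleph_2}$ fails. Moreover, the failure is witnessed by a system whose generated tree has no branch.

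By Specker [16], $2^\mu=\mu^+$ yields a $\mu^{++}$-Aronszajn tree. So Theorems A and B give the following.

**Corollary D.** Assume $\mathrm{TP}_\kappa$, and let $\mu>\kappa$ be a singular strong limit cardinal. If $\mu<\aleph_\mu$, or if (I) or (II) holds, then the tree property fails at $\mu^{++}$.

Thus the analogue of the theorem of [5] for the strong tree property is inconsistent. So is its analogue with $\aleph_\omega$ strong limit.

**Scope.** Theorem C settles Question 3, and also [4, Question 1.2]. Theorems A and B answer Question 1 positively except when $\kappa$ is a successor, $\mu=\aleph_\mu$, and (II) fails. I do not settle that case. Question 2 has a negative answer except possibly in a universe with no weakly inaccessible cardinals in which every singular strong limit cardinal is a fixed point of the $\aleph$ function.

### Method

Hayut and Unger [8] showed that ITP is compatible with weak square and with very good scales. Their key observation is that a wide coherent object can accommodate $\kappa$ different threads at one limit stage, so thin trees cannot detect it.

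We apply this observation to objects made of countably many rows that cohere modulo finitely many rows. If the rows are wide, their argument shows that ITP cannot detect the object, which gives Theorem C. If the rows are thin, the whole object generates a thin tree (Lemma 2). For Theorems A and B we extract an object with thin rows from a failure of SCH.

The use of sequences whose traces stabilize comes from work on covering matrices [18, 12]. The club-guessing and characteristic-function techniques are Shelah's [13, 1].

"Almost all $n$" means all but finitely many.

## 2. Proof of Theorem C

A *concrete system* is a sequence $\langle S_x:x\in I\rangle$, with $I$ cofinal in $\mathcal P_\kappa\lambda$ and $\emptyset\ne S_x\subseteq\mathcal P(x)$, such that for all $x\subseteq y$ in $I$ some $t\in S_y$ has $t\cap x\in S_x$. It is *narrow* if $(\sup_x|S_x|)^+<\kappa$.

The principle $\mathrm{cNSP}_\kappa$ says that every narrow concrete system has a set $b$ with $b\cap x\in S_x$ for cofinally many $x\in I$. Such a $b$ is a branch of the *generated tree*, whose level $x$ is $\{t\cap x:t\in S_y,\ x\subseteq y\in I\}$.

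Start with a model $V$ in which $\mathrm{ITP}_{\aleph_2}$ is indestructible under $\aleph_2$-directed closed forcing. One such model is given in [8]. Any model of PFA also works, since PFA implies $\mathrm{ITP}_{\aleph_2}$ [20] and is preserved by such forcing [9]. Note that $2^{\aleph_0}\ge\aleph_2$.

Let $\mathbb P$ consist of the functions $p:\omega\times\alpha\to2$ with $\alpha<\omega_2$, ordered by extension. Call $\alpha$ the length of $p$, and $p(n,\cdot)$ its $n$th row. Write $q\le^*p$ if almost all rows of $q$ extend the corresponding rows of $p$. Write $q=^*p$ if almost all rows are equal. Let $\mathbb S=(\mathbb P,\le^*)$.

If $q\le^*p$, then changing finitely many rows of $q$ gives $q'\le p$ with $q'=^*q$. So the identity is a projection from $\mathbb P$ to $\mathbb S$. Let $G$ be $\mathbb P$-generic, let $g=\bigcup G$, and let $G^*$ be the induced $\mathbb S$-generic filter. It consists of the conditions that are $=^*$ to a member of $G$.

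Our model is $V[G^*]$. Since $\mathbb P$ is $\aleph_2$-directed closed, it adds no $\omega_1$-sequences, and $V[G]\models\mathrm{ITP}_{\aleph_2}$.

**The system.** In $V[G^*]$, choose $p^\alpha\in G^*$ of length $\alpha$ for each $0<\alpha<\omega_2$. Put $x_\alpha=\omega\times\alpha\times2$. Let $S_{x_\alpha}$ consist of the graphs of $p^\alpha\restriction([m,\omega)\times\alpha)$ for $m<\omega$. This is a concrete system on $\omega\times\omega_2\times2$ with countable levels, so it is narrow.

Suppose $b\in V[G^*]$ is a branch of the generated tree. For each $\alpha$, almost all rows of $b$ agree below $\alpha$ with those of $g$. Some row agrees for unboundedly many $\alpha$, so $g(n,\cdot)\in V[G^*]$ for some $n$. But $G^*$ is definable from the rows of $g$ above $n$, and row $n$ is generic over those rows. This is a contradiction.

**Preservation of ITP.** Stationarity is downward absolute. So it suffices to show that every branch $b\in V[G]$ of a thin $(\aleph_2,\lambda)$-tree $T\in V[G^*]$ belongs to $V[G^*]$. Fix an $\mathbb S$-name $\dot T$ for $T$ that is forced to be thin, and work below a condition of $G$ forcing that $\dot b$ is a branch of it.

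An *$m$-split* is a pair of conditions that have the same rows $\ge m$ and decide some statement "$\xi\in\dot b$" in opposite ways. We claim that for each $m$, the conditions with no $m$-split below them are dense. The proof is the splitting argument of [8].

Suppose every extension of $p$ has an $m$-split below it. Enumerate $2^{<\omega}$ in type $\omega$, with initial segments first, and set $p_\emptyset=p$. When $\sigma$ is reached, first extend $p_\sigma$ so that its rows $\ge m$ equal those of the most recently chosen conditions. Then choose an $m$-split $p_{\sigma0},p_{\sigma1}$ below it, witnessed by $\xi_\sigma$.

The conditions $p_f=\bigcup_kp_{f\restriction k}$, for $f\in2^\omega$, all have the same rows $\ge m$. Let $x=\{\xi_\sigma:\sigma\in2^{<\omega}\}$. Choose $r$ that is $\le^*$ every $p_f$ and decides $\dot T_x$ in $\mathbb S$. This is possible because no $\omega_1$-sequences are added.

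Each $p_f$ has an extension that is $=^*r$, and a further extension deciding $\dot b\cap x$. This gives $2^{\aleph_0}$ distinct members of the decided value of $\dot T_x$, contradicting thinness. The claim follows.

By countable closure, some $p\in G$ has no $m$-split below it for any $m$. We show that
$$b=\{\xi:\exists q\in G^*\ (q\le p\text{ and }q\Vdash_{\mathbb P}\xi\in\dot b)\}.$$
The inclusion $\subseteq$ is clear. Suppose $q$ witnesses that $\xi$ belongs to the right side, but $\xi\notin b$. Take $q'\le p$ in $G$, longer than $q$, forcing $\xi\notin\dot b$. Then $q'\le^*q$, so there is $q''\le q$ with $q''=^*q'$. Now $q',q''$ form an $m$-split below $p$ for some $m$, a contradiction. Hence $b\in V[G^*]$. ∎

## 3. Preliminaries for Theorems A and B

### Facts from pcf theory

A set $A$ of regular cardinals is *progressive* if $|A|<\min A$. Suppose $A$ is progressive and unbounded in a singular cardinal $\gamma$, and order $\prod A$ by $<^*$, domination modulo bounded sets.

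- Call $A$ *short* if $\prod A$ has a scale (an increasing cofinal sequence) of length $\gamma^+$.
- Call $A$ *long* if every $\gamma^+$ members of $\prod A$ have an upper bound.

These properties exclude each other, and both pass to unbounded subsets. We use the following theorems of Shelah; see [1, 13].

**(F1)** For $A$ and $\gamma$ as above there is $B(A)\subseteq A$ with $\operatorname{pcf}B(A)\subseteq\gamma^++1$ and $\gamma^+\notin\operatorname{pcf}(A\setminus B(A))$. Unbounded subsets of $B(A)$ are short, and unbounded subsets of $A\setminus B(A)$ are long.

Consequently, every short subset of $A$ is contained in $B(A)$ modulo a bounded set. Also, $\operatorname{pp}(\gamma)=\gamma^+$ if and only if there is no long set in $\gamma$, if and only if every progressive set unbounded in $\gamma$ is short.

**(F2)** Every singular $\gamma$ has a short set of order type $\operatorname{cf}\gamma$. If $\operatorname{cf}\gamma>\omega$, it can be taken to be $\{\nu^+:\nu\in C\}$ for a club $C\subseteq\gamma$.

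**(F3)** If $A$ and $A'$ are progressive and $A'\subseteq\operatorname{pcf}A$, then $\operatorname{pcf}A'\subseteq\operatorname{pcf}A$.

**(F4)** If $\mu>\tau$ is singular and the set $R$ of regular cardinals in $(\tau,\mu)$ has size at most $\tau$, then $\operatorname{cf}([\mu]^\tau,\subseteq)=\max\operatorname{pcf}R$.

**(F5)** If $\mu$ is singular, $\operatorname{cf}\mu>\omega$, and $\operatorname{pp}(\nu)=\nu^+$ for stationarily many $\nu<\mu$, then $\operatorname{pp}(\mu)=\mu^+$.

**(F6)** If $\nu>\operatorname{cf}\nu=\omega$ and $\operatorname{pp}(\nu')=\nu'^+$ for all singular $\nu'\le\nu$, then $\operatorname{cf}([\nu]^{\aleph_0},\subseteq)=\nu^+$. This is a special case of [14, Lemma 7.2].

**(F7)** For regular uncountable $\rho$ there are sets $c_\eta\subseteq\rho^{++}$ of order type $\rho$, for $\eta<\rho^{++}$, such that every club in $\rho^{++}$ contains some $c_\eta$.

The following is a variant of [1, Lemma 2.19].

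**Lemma 1.** Let $\rho$ be regular and uncountable, let $|x|<\rho$, let $J$ be an ideal on $x$, and let $\operatorname{cf}\delta>\rho^{++}$. Let $\langle z_\alpha:\alpha<\delta\rangle$ be a $\subseteq_J$-increasing sequence of subsets of $x$. Suppose that for every $\alpha<\delta$ of cofinality $\rho^{++}$, we have $z_\beta\subseteq z_\alpha$ for club many $\beta<\alpha$. Then the sequence is eventually constant modulo $J$.

*Proof.* Suppose not, and fix sets $c_\eta$ as in (F7). We build a continuous increasing sequence $\langle\alpha_i:i<\rho^{++}\rangle$ below $\delta$. Given $\alpha_i$, put
$$u_{\eta,i}=\bigcup\{z_{\alpha_j}:j\in c_\eta,\ j\le i\}.$$
Choose $\beta_i\in[\alpha_i,\delta)$ such that every $u_{\eta,i}$ that is $J$-contained in some $z_\alpha$ is $J$-contained in $z_{\beta_i}$. Then choose $\alpha_{i+1}>\beta_i$ with $z_{\alpha_{i+1}}\not\subseteq_Jz_{\beta_i}$.

Let $\alpha^*=\sup_i\alpha_i$. There is $\eta$ with $z_{\alpha_j}\subseteq z_{\alpha^*}$ for all $j\in c_\eta$. Hence $u_{\eta,i}\subseteq_Jz_{\beta_i}$ for all $i$. For $i<j$ in $c_\eta$ we have $z_{\alpha_j}\not\subseteq_Jz_{\beta_i}$, so $u_{\eta,i}\subsetneq u_{\eta,j}$. This is a strictly increasing $\rho$-sequence of subsets of $x$, which is impossible. ∎

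### Models

Fix a sufficiently large regular $\Theta$, and let $H$ be $(H(\Theta),\in)$ with a well-order. When applied to objects other than ordinals, "least" refers to this well-order.

For regular $\theta>\kappa$, a *$\theta$-model* is the union $X$ of a continuous increasing chain $\langle X_i:i<\kappa\rangle$ of elementary submodels of $H$ such that
$$\kappa,\theta\in X_0,\qquad |X_i|<\theta,\qquad X_i\cap\theta\in\theta,\qquad X_i\in X_{i+1}.$$

We use the following properties.

- Every subset of $H$ of size $<\theta$ is contained in a $\theta$-model.
- A $\theta$-model $X$ has size $<\theta$, and every element of $X$ of size $<\theta$ is a subset of $X$.
- $X$ contains the supremum of every small set of its ordinals. Indeed, such a set lies in some $X_i$, and the closure of $X_i\cap\mathrm{Ord}$ is an element of $X$ of size $<\theta$.

Write $\chi_X(\lambda)=\sup(X\cap\lambda)$.

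## 4. A thin tree from thin rows

Call a family $\mathcal F$ of sets *thin* if, for every small $x$, the set of traces $\{F\cap x:F\in\mathcal F\}$ is small.

In this section $\langle\mu_n:n<\omega\rangle$ is an increasing sequence of regular cardinals with supremum $\mu$, and $\mu_0>\kappa^{++}$. An array of sets $\langle Z_n^\alpha:\alpha<\mu^+,\ n<\omega\rangle$ is *admissible* if the following hold.

1. For $\alpha<\beta$, we have $Z^\alpha_n\subseteq Z^\beta_n$ for almost all $n$.
2. For each $n$, the family $\{Z_n^\alpha:\alpha<\mu^+\}$ is thin.
3. For every small $x$ there is $\alpha$ such that, for every $\beta>\alpha$, we have $Z^\beta_n\cap x=Z_n^\alpha\cap x$ for almost all $n$.

**Lemma 2.** Assume $\mathrm{TP}(\kappa,\lambda)$. Let $\langle Z^\alpha_n\rangle$ be an admissible array of subsets of a set $S$ of size $\lambda$. Then there are sets $b_n\subseteq\bigcup_\alpha Z_n^\alpha$ such that:

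- (a) For every $\alpha$, we have $Z_n^\alpha\subseteq b_n$ for almost all $n$.
- (b) If $N\subseteq\omega$ and $h(n)\in b_n$ for $n\in N$, then for some $\alpha$ we have $h(n)\in Z^\alpha_n$ for almost all $n\in N$.
- (c) If $\{\mu_n:n<\omega\}$ is long and $|Z_n^\alpha|<\mu_n$ for all $\alpha$ and $n$, then $|b_n|<\mu_n$ for almost all $n$.

*Proof.* For $x\subseteq\omega\times S$, write $x_n$ for its $n$th section. For small $x$, let $T_x$ consist of the sets $t\subseteq x$ such that:

- for every $n$ there is $\alpha$ with $t_n=Z^\alpha_n\cap x_n$;
- for all sufficiently large $\alpha$, we have $t_n=Z_n^\alpha\cap x_n$ for almost all $n$.

By clause 3, $T_x$ is nonempty. Both requirements are preserved under restriction. Any two members of $T_x$ differ in only finitely many sections, and by clause 2 each section has fewer than $\kappa$ possible values. So $T$ is a thin tree.

Let $b$ be a branch. Considering singletons $x$ shows that $b_n\subseteq\bigcup_\alpha Z_n^\alpha$.

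If (a) fails for $\alpha$, choose $h(n)\in Z_n^\alpha\setminus b_n$ for infinitely many $n$, and let $x$ be the graph of $h$. For large $\beta>\alpha$ and almost all $n$,
$$b_n\cap x_n=Z_n^\beta\cap x_n\supseteq Z_n^\alpha\cap x_n,$$
a contradiction. For (b), take $x$ to be the graph of the given $h$.

For (c), suppose there are injections $e_n:\mu_n\to b_n$ for all $n$ in an infinite set $N$. Put $g_\alpha(n)=\sup e_n^{-1}[Z_n^\alpha]<\mu_n$. Choose $g\in\prod_{n\in N}\mu_n$ with $g_\alpha<^*g$ for all $\alpha<\mu^+$. Then $h(n)=e_n(g(n))$ contradicts (b). ∎

**Lemma 3.** For each $n$, let $\mathcal F_n$ be a thin family in which any fewer than $\mu_n$ members are contained in a single member. Given $W^\alpha_n\in\mathcal F_n$ for $\alpha<\mu^+$, there is an admissible array with $W_n^\alpha\subseteq Z_n^\alpha\in\mathcal F_n$.

*Proof.* Proceed by recursion on $\alpha$. Write $\alpha$ as an increasing union $\bigcup_nD^\alpha_n$ with $|D^\alpha_n|<\mu_n$. If $\operatorname{cf}\alpha=\kappa^{++}$, arrange that $D^\alpha_0$ contains a club in $\alpha$. Choose $Z_n^\alpha\in\mathcal F_n$ containing $W_n^\alpha$ and every $Z_n^\beta$ with $\beta\in D^\alpha_n$.

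Clauses 1 and 2 are clear. For clause 3, apply Lemma 1 with $\rho=\kappa$ to
$$z_\alpha=\bigcup_n\{n\}\times(Z_n^\alpha\cap x),$$
using the ideal of subsets of $\omega\times x$ with finitely many nonempty sections. ∎

## 5. Proof of Theorem A

**Proposition 4.** Assume $\mathrm{TP}(\kappa,\mu)$, and let $\langle\mu_n\rangle$ be as in §4. If $\{\mu_n:n<\omega\}$ is long, then $\{\mu_n^+:n<\omega\}$ is not short.

*Proof.* We first show that for regular $\theta>\kappa$, the family of sets $X\cap\theta^+$, with $X$ a $\theta$-model, is thin. This is the calculation behind Shelah's partial squares at successors of regular cardinals.

For $\beta<\theta^+$, let $e_\beta:\theta\to\beta+1$ be the least surjection. Let $x\subseteq\theta^+$ be small, and put $\beta=\sup(X\cap x)$. Then $\beta\in X$, so
$$X\cap x=x\cap e_\beta[X\cap\theta].$$
There are at most $|x|+\aleph_0$ possible values of $\beta$. For each of them, the increasing sequence $\langle x\cap e_\beta[\xi]:\xi<\theta\rangle$ takes at most $|x|+\aleph_0$ values. Since $X\cap\theta$ is an ordinal, the family is thin.

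Now suppose $\langle f_\alpha:\alpha<\mu^+\rangle$ is a scale in $\prod_n\mu_n^+$. Lemma 3, applied to these families with $\theta=\mu_n$, gives an admissible array with
$$f_\alpha(n)\in Z^\alpha_n\subseteq\mu_n^+,\qquad|Z_n^\alpha|<\mu_n.$$
Take $\langle b_n\rangle$ from Lemma 2. By (c), $\sup b_n<\mu_n^+$ for almost all $n$. By (a), the function $n\mapsto\sup b_n$ bounds the whole scale. This is a contradiction. ∎

*Proof of Theorem A.* Let $R$ be the set of regular cardinals in $(\tau,\mu)$. Then $|R|\le\tau$, so every member of $R$ is a successor cardinal. By (F4), it suffices to prove $\max\operatorname{pcf}R=\mu^+$.

Arguing by induction with $\tau$ fixed, we may assume that $\max\operatorname{pcf}(R\cap\nu)=\nu^+$ for all singular $\nu\in(\tau,\mu)$. Put $B=B(R)$ and $R'=R\setminus B$. If $R'$ is bounded in $\mu$, then $\operatorname{pcf}R'\subseteq\mu$ by the induction hypothesis, and we are done.

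Suppose $R'$ is unbounded, and let
$$L=\{\nu^+:\nu<\mu\text{ is a limit point of }R'\}.$$
The induction hypothesis gives $L\subseteq\operatorname{pcf}R'$. By (F3), $\mu^+\notin\operatorname{pcf}L$. If $\operatorname{cf}\mu>\omega$, this contradicts (F2). So $\operatorname{cf}\mu=\omega$. Also, $L\cap B$ is bounded in $\mu$, whereas $B$ is unbounded by (F2).

Take any $\theta\in R'$ above $\sup(L\cap B)$, and write $\min(B\setminus\theta)=\sigma^+$. Then $\sigma\ge\theta$. If $\sigma$ were singular, it would be a limit point of $R'$, giving $\sigma^+\in L\cap B$. So $\sigma$ is regular, and $\sigma\in R'$.

We can therefore choose an increasing cofinal sequence of cardinals $\mu_n\in R'$, above $\kappa^{++}$, with $\mu_n^+\in B$. By (F1), this contradicts Proposition 4. ∎

## 6. Proof of Theorem B

We first record a local form of (F6).

**Lemma 5.** Let $\theta<\lambda$ be infinite cardinals with $\lambda$ regular. If $\operatorname{pp}(\nu)=\nu^+$ for all singular $\nu\in(\theta,\lambda)$, then $\operatorname{cf}([\lambda]^{\le\theta},\subseteq)=\lambda$.

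*Proof.* Force with $\mathrm{Col}(\omega,\theta)$. In the extension, let $\nu<\lambda$ be singular. A tail of any progressive set unbounded in $\nu$ is covered by a progressive ground-model set in $(\theta,\nu)$, whose scale remains a scale. So $\operatorname{pp}(\nu)=\nu^+$ there.

Still in the extension, induction gives $\operatorname{cf}([\lambda']^{\aleph_0},\subseteq)=\lambda'$ for all regular uncountable $\lambda'\le\lambda$. The only nontrivial step is at successors of singular cardinals of cofinality $\omega$, where (F6) applies.

In the ground model, take names for the $\lambda$ members of a cofinal family. Replace each name by the set of its possible elements, which has size at most $\theta$. These sets are cofinal in $[\lambda]^{\le\theta}$. ∎

Taking $\theta=\max(\kappa,\operatorname{cf}\mu)$ and $\lambda=\mu^+$ shows that the arithmetic conclusion of Theorem B follows from the conclusion about pp.

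So assume the hypotheses of Theorem B, and suppose that $\mu>\kappa$ is the least singular cardinal with $\operatorname{pp}(\mu)>\mu^+$. By (F5), $\operatorname{cf}\mu=\omega$. Fix a long set $\{\mu_n:n<\omega\}$, enumerated increasingly, with $\mu_0>\kappa^{++}$.

### A minimal short sequence

**Lemma 6.** After passing to a subsequence of $\langle\mu_n\rangle$, there is a short set $\{\Lambda_n:n<\omega\}$ with $\mu_n<\Lambda_n<\mu_{n+1}$ and the following property. If $N\subseteq\omega$ is infinite and $\lambda_n\in[\mu_n,\Lambda_n)$ is regular for $n\in N$, then $\{\lambda_n:n\in N\}$ is long.

*Proof.* By (F2), after passing to a subsequence there is a short set $A_0$ consisting of one point from each interval $I_n=[\mu_n,\mu_{n+1})$. We build increasing countable sets $A_i$ for $i<\omega_1$, taking unions at limits.

Given $A_i$, the cardinal $\Lambda^i_n=\min(B(A_i)\cap I_n)$ is defined for almost all $n$. These cardinals form a short set, so $\Lambda_n^i>\mu_n$ for almost all $n$. If they have the required property, we discard finitely many indices and stop. Otherwise, (F1) gives a short set $a_i=\{\lambda_n:n\in N\}$ with $\lambda_n\in[\mu_n,\Lambda_n^i)$. Put $A_{i+1}=A_i\cup a_i$.

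Suppose the construction never stops. Let $A=\bigcup_iA_i$, and let $\Lambda_n=\min(B(A)\cap I_n)$, which is defined for almost all $n$. Some $A_i$ contains all the $\Lambda_n$. They form a short set, so $\Lambda_n^i\le\Lambda_n$ for almost all $n$. But $a_i$ is almost contained in $B(A)$, contradicting the minimality of $\Lambda_n$. ∎

Fix such sequences for the rest of the proof.

### Two thin families

For an ordinal-valued function $f$, put
$$\Gamma(f)=\{(\lambda,\xi):\lambda\in\operatorname{dom}f,\ \xi<f(\lambda)\}.$$
In Lemmas 7–9, $\theta$ is a regular cardinal in $(\kappa,\mu)$. Hypotheses (I) and (II) enter only through the next lemma.

**Lemma 7.** Let $\gamma\in(\theta,\mu)$ be singular with $\operatorname{cf}\gamma<\kappa$. Let $A\subseteq[\theta,\gamma)$ be an unbounded set of regular cardinals with $|A|<\theta$.

- (a) Let $x$ be small, and let $X^\zeta$, for $\zeta<\kappa$, be $\theta$-models with $A\in X^\zeta$. Then there are $\gamma'<\gamma$ and $\kappa$ many $\zeta$ for which the sets $\Gamma(\chi_{X^\zeta}\restriction(A\setminus\gamma'))\cap x$ are equal.
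- (b) Let $X,X'$ be $\theta$-models with $A\in X\cap X'$. If $\chi_X$ and $\chi_{X'}$ agree on a tail of $A$, then $\chi_X(\gamma^+)=\chi_{X'}(\gamma^+)$.

*Proof.* By the minimality of $\mu$, the set $A$ is short. We first find a scale $\langle f_\alpha:\alpha<\gamma^+\rangle$ in $\prod A$ and a club $E\subseteq\gamma^+$ with this property:

> $(\dagger)$ If $\delta\in E$ has cofinality $\kappa$ and $x$ is small, then $\langle\Gamma(f_\alpha)\cap x:\alpha<\delta\rangle$ is eventually constant modulo sets whose first coordinates are bounded in $\gamma$.

Under (I), build the scale so that, for each limit $\alpha$ of cofinality $<\kappa$, $f_\alpha$ dominates $f_\beta$ pointwise for club many $\beta<\alpha$. This is possible since $\min A>\kappa$. Lemma 1, with $\rho=(|x|+\aleph_0)^+$, gives $(\dagger)$ for $E=\gamma^+$.

Under (II), take any scale. There are small sets $a_\xi\subseteq\gamma^+$ and a club $E$ such that each $\delta\in E$ of cofinality $\kappa$ has a cofinal subset $c$ of type $\kappa$ whose proper initial segments belong to $\{a_\xi:\xi<\delta\}$. Shrink $E$ so that, for $\xi<\delta\in E$, the pointwise supremum of $\{f_\beta:\beta\in a_\xi\}$ is $<^*f_\alpha$ for some $\alpha<\delta$.

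For small $x$, the union $\bigcup_{\beta\in c}(\Gamma(f_\beta)\cap x)$ is attained on a proper initial segment of $c$. It is therefore contained, modulo a bounded set, in one $\Gamma(f_\alpha)$ with $\alpha<\delta$. This gives $(\dagger)$.

Take the least such scale and club. They belong to every $\theta$-model $X$ with $A\in X$. For such an $X$, put $\delta_X=\chi_X(\gamma^+)\in E$. Since $A\subseteq X$, we have $f_\alpha<^*\chi_X\restriction A$ for all $\alpha<\delta_X$.

In fact $\chi_X\restriction A$ is a least upper bound of these functions. To see this, let $g$ be any upper bound. Each $\chi_{X_i}\restriction A$ lies in $X\cap\prod A$, so it is $<^*f_\alpha$ for some $\alpha\in X$, and hence $<^*g$. Since $\operatorname{cf}\gamma<\kappa$, one tail of $A$ works for unboundedly many $i$. Thus $\chi_X\restriction A\le^*g$.

If $\delta_X<\delta_{X'}$, it follows that
$$\chi_X\restriction A\le^*f_{\delta_X}<^*\chi_{X'}\restriction A.$$
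This proves (b).

For (a), pass to a subsequence on which $\delta_{X^\zeta}$ is constant or strictly increasing. In the first case, the functions $\chi_{X^\zeta}\restriction A$ are equal modulo bounded sets. In the second, apply $(\dagger)$ at $\sup_\zeta\delta_{X^\zeta}$, obtaining a point $\alpha_0$ of stabilization. For all large $\zeta$,
$$f_{\alpha_0}\le^*\chi_{X^\zeta}\restriction A\le^*f_{\delta_{X^\zeta}}.$$
In either case, $\kappa$ many of the traces equal a fixed set modulo bounded sets. Since $\operatorname{cf}\gamma<\kappa$, one bound works for $\kappa$ many of them. ∎

**Lemma 8.** Let $A$ be a set of fewer than $\theta$ regular cardinals in $[\theta,\mu)$, bounded in $\mu$. Then the family
$$\{\Gamma(\chi_X\restriction A):X\text{ is a }\theta\text{-model and }A\in X\}$$
is thin.

*Proof.* Suppose there are at least $\kappa$ traces on a small set $x\subseteq A\times\mu$. Let $\gamma$ be least such that there are at least $\kappa$ traces on $x\cap(\gamma\times\mu)$.

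On a single column of $x$ there are at most $|x|+\aleph_0$ traces. Hence $\gamma$ is a limit of first coordinates of members of $x$. So $\gamma$ is singular with $\operatorname{cf}\gamma<\kappa$, and both $\gamma$ and $A\cap\gamma$ belong to every model under consideration.

By Lemma 7(a), $\kappa$ many distinct traces below $\gamma$ agree from some $\gamma'<\gamma$ on. They must be distinct below $\gamma'$, contradicting the choice of $\gamma$. ∎

**Lemma 9.** Let $\Lambda<\mu$, and put
$$P_\Lambda(X)=\{X\cap(\xi+1):\xi\in X\cap\Lambda\}.$$
Then $\{P_\Lambda(X):X\text{ is a }\theta\text{-model}\}$ is thin.

*Proof.* Suppose $x$ is small and the traces $P_\Lambda(X^\zeta)\cap x$, for $\zeta<\kappa$, are distinct and nonempty. We may assume that each member of $x$ is a set of ordinals with a maximum.

Let $u_\zeta$ be the union of the $\zeta$th trace. That trace consists exactly of the members of $x$ that are initial segments of $u_\zeta$, so the $u_\zeta$ are distinct. Discard those that belong to $x$. For the others, $\sup u_\zeta$ is a limit point of the small set $\{\max s:s\in x\}$.

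We may thus assume that all the $u_\zeta$ have the same supremum $\gamma$. Then $\operatorname{cf}\gamma<\kappa$, $\gamma\in X^\zeta$, and $u_\zeta=X^\zeta\cap\gamma$. For $\beta<\gamma$, each $X^\zeta\cap\beta$ equals $s\cap\beta$ for some $s\in x$. Hence:

> $(\ddagger)$ For every $\beta<\gamma$, the set $\{X^\zeta\cap\beta:\zeta<\kappa\}$ is small.

If $\gamma$ is not a cardinal, then $X^\zeta\cap\gamma$ is determined by $X^\zeta\cap|\gamma|$ through the least bijection. This contradicts $(\ddagger)$. If $\gamma<\theta$, then every $u_\zeta$ equals $\gamma$. So $\gamma$ is a singular cardinal above $\theta$.

Let $A$ be the least unbounded set of regular cardinals in $(\theta,\gamma)$ of order type $\operatorname{cf}\gamma$. It belongs to every $X^\zeta$. By $(\ddagger)$, the set
$$y=\{(\lambda,\chi_{X^\zeta}(\lambda)):\lambda\in A,\ \zeta<\kappa\}$$
is small. Lemma 7(a), applied to $y$, gives $\kappa$ many models whose characteristic functions agree on a tail of $A$. By Lemma 7(b), we may assume that $\chi_{X^\zeta}(\gamma^+)$ is independent of $\zeta$.

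For $\lambda\in A$, let $\mathcal I_\lambda(X)$ be the ideal generated by $X\cap[\gamma^+]^{\le\lambda}$. Let $X$ and $X'$ be any two of our models.

*Claim 1.* $\mathcal I_\lambda(X)=\mathcal I_\lambda(X')$ for all large $\lambda\in A$.

By Lemma 5 there is a list $\langle K_\alpha:\alpha<\gamma^+\rangle$ of subsets of $\gamma^+$ that includes a cofinal subset of $[\gamma^+]^{\le\lambda}$ for every $\lambda\in A$. The least such list belongs to both models. For $K\in[\gamma^+]^{\le\lambda}$, put
$$U_\lambda(K)=\bigcup\{K_\alpha:\alpha\in K,\ |K_\alpha|\le\lambda\}.$$

For each $i<\kappa$, there is $\alpha\in X$ with $X_i\cap\gamma^+\subseteq K_\alpha$ and $|K_\alpha|\le\min A$. Choose $\beta\in X'\cap\gamma^+$ above $\alpha$, and a surjection $e:\gamma\to\beta$ in $X'$. For large $\lambda\in A$ we have $\alpha\in e[\lambda]$, and then
$$X_i\cap\gamma^+\subseteq U_\lambda(e[\lambda])\in X'.$$
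Since $|A|<\kappa$, one lower bound on $\lambda$ works for unboundedly many $i$. So, for all large $\lambda$, every $X_i\cap\gamma^+$ belongs to $\mathcal I_\lambda(X')$.

Fix such a $\lambda$. Any $K\in X\cap[\gamma^+]^{\le\lambda}$ is contained in some $K_\alpha$ of size at most $\lambda$ with $\alpha\in X$. This $\alpha$ belongs to some $K'\in X'\cap[\gamma^+]^{\le\lambda}$, so $K\subseteq U_\lambda(K')\in X'$. Claim 1 follows by symmetry.

*Claim 2.* If $\mathcal I_\lambda(X)=\mathcal I_\lambda(X')$ and $X\cap\lambda=X'\cap\lambda$, then $X\cap\gamma^+=X'\cap\gamma^+$.

The sets $E_i=\bigcup(X_i\cap[\gamma^+]^{\le\lambda})$ belong to $X$ and have size at most $\lambda$. They form a continuous increasing chain generating $\mathcal I_\lambda(X)$. Define $E_i'$ similarly for $X'$. Since the ideals are equal, $E_i=E_i'\neq\emptyset$ for club many $i$.

For such $i$, the least surjection $\pi:\lambda\to E_i$ belongs to both models. Therefore
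$$X\cap E_i=\pi[X\cap\lambda]=\pi[X'\cap\lambda]=X'\cap E_i.$$
Taking the union over these $i$ proves Claim 2.

Now compare each $X^\zeta$ with $X^0$. By Claim 1, there is one $\lambda\in A$ for which $\kappa$ many of the ideals $\mathcal I_\lambda(X^\zeta)$ coincide. By $(\ddagger)$, two of these models have the same intersection with $\lambda$. Claim 2 contradicts the distinctness of the $u_\zeta$. ∎

### Completing the proof

We apply the strong tree property twice, once with each thin family.

**Lemma 10.** Let $A_n$ be a set of fewer than $\mu_n$ regular cardinals in $[\mu_n,\Lambda_n)$. Let $g_n^\alpha\in\prod A_n$ for $\alpha<\mu^+$. Then there are $g_n\in\prod A_n$ such that, for every $\alpha$, $g_n^\alpha\le g_n$ pointwise for almost all $n$.

*Proof.* Apply Lemma 3 to the families of Lemma 8, with $\theta=\mu_n$ and $A=A_n$. We obtain an admissible array $Z_n^\alpha=\Gamma(z_n^\alpha)$ with $g_n^\alpha\le z_n^\alpha\in\prod A_n$. Take $\langle b_n\rangle$ from Lemma 2, and for $\lambda\in A_n$ put
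$$g_n(\lambda)=\sup\{\xi+1:(\lambda,\xi)\in b_n\}\le\lambda.$$
By Lemma 2(a), it suffices to show that $g_n\in\prod A_n$ for almost all $n$. The remaining $g_n$ can then be changed arbitrarily.

Otherwise there are an infinite set $N$ and $\lambda_n\in A_n$ with $g_n(\lambda_n)=\lambda_n$ for $n\in N$. By Lemma 6, $\{\lambda_n:n\in N\}$ is long. So some $h\in\prod_{n\in N}\lambda_n$ eventually dominates each function $n\mapsto z_n^\alpha(\lambda_n)$. Increasing $h$, we may assume that $(\lambda_n,h(n))\in b_n$ for $n\in N$. This contradicts Lemma 2(b). ∎

Fix a scale $\langle f_\alpha:\alpha<\mu^+\rangle$ in $\prod_n\Lambda_n$. We build $\mu_n$-models $Y_n^\alpha=\bigcup_{i<\kappa}Y^\alpha_{n,i}$, simultaneously for all $\alpha$ and $n$, by recursion on $i$. Each $Y^\alpha_{n,i}$ is an elementary submodel of $H$ of size $<\mu_n$ whose intersection with $\mu_n$ is an ordinal. Start with $\kappa,\mu_n,f_\alpha(n)\in Y^\alpha_{n,0}$, and take unions at limits.

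At stage $i+1$, let $A_{n,i}^\alpha$ be the set of regular cardinals in $Y^\alpha_{n,i}\cap[\mu_n,\Lambda_n)$. For each $\alpha$, Lemma 10 gives $g_{n,i}^\alpha\in\prod A_{n,i}^\alpha$ such that, for every $\beta<\mu^+$,
$$\chi_{Y^\beta_{n,i}}\restriction A_{n,i}^\alpha\le g_{n,i}^\alpha\quad\text{for almost all }n.\tag{1}$$
By recursion on $\alpha$, choose $Y^\alpha_{n,i+1}$ having $Y^\alpha_{n,i}$ and $g^\alpha_{n,i}$ as elements. Using the sets $D^\alpha_n$ from Lemma 3, arrange also that for $\alpha<\beta$,
$$Y^\alpha_{n,i+1}\subseteq Y^\beta_{n,i+1}\quad\text{for almost all }n.\tag{2}$$

*Claim.* If $\alpha<\beta$, then $Y_n^\alpha\cap\Lambda_n$ is an initial segment of $Y_n^\beta\cap\Lambda_n$ for almost all $n$.

There is $m$ such that, for unboundedly many $i<\kappa$, both (1) and (2) hold for all $n\ge m$. Fix $n\ge m$, and write $Y=Y_n^\alpha$ and $Y'=Y_n^\beta$. Then $Y\subseteq Y'$.

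Moreover, $\chi_Y(\lambda)=\chi_{Y'}(\lambda)$ for every regular $\lambda\in Y\cap\Lambda_n$. For $\lambda\ge\mu_n$ this follows from (1), since $g^\alpha_{n,i}(\lambda)\in Y$ for all large $i$. For $\lambda<\mu_n$ it holds because $\lambda\subseteq Y$.

Suppose an ordinal $\xi\in Y'\setminus Y$ lies below a member of $Y\cap\Lambda_n$. Let $\eta$ be the least ordinal of $Y$ above $\xi$. It is a limit ordinal. Take an increasing cofinal map $c:\lambda\to\eta$ in $Y$, where $\lambda=\operatorname{cf}\eta$. The least $j$ with $c(j)>\xi$ belongs to $Y'$ and exceeds every member of $Y\cap\lambda$. This contradicts $\chi_Y(\lambda)=\chi_{Y'}(\lambda)$, and the claim follows.

Finally, put $Z_n^\alpha=P_{\Lambda_n}(Y_n^\alpha)$. We check that this array is admissible. Clause 1 follows from the claim, and clause 2 is Lemma 9.

For clause 3, let $x$ be small. Choose $\alpha$ such that, for almost all $n$, $f_\alpha(n)$ exceeds $\max s$ for every $s\in x\cap\bigcup_\beta Z_n^\beta$. Since $f_\alpha(n)\in Y_n^\alpha$, the claim shows that for every $\beta>\alpha$ we have $Z_n^\beta\cap x=Z_n^\alpha\cap x$ for almost all $n$.

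Take $\langle b_n\rangle$ from Lemma 2. By (c), $|b_n|<\mu_n<\Lambda_n$ for almost all $n$. For these $n$,
$$h(n)=\sup\{\max s:s\in b_n\}<\Lambda_n.$$
By (a), $f_\alpha\le^*h$ for every $\alpha<\mu^+$. This contradicts the cofinality of the scale and proves Theorem B. ∎
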